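\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\eps}{\epsilon}
\newcommand{\ca}{\mathcal}
\newcommand{\gen}[1]{\langle #1\rangle}
\def\P{\mathbf P}
\def\E{\mathbf E}
\def\F{\mathbf F}
\def\Po{\mathrm{Po}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\GU{\mathrm{GU}}
\def\SU{\mathrm{SU}}
\def\Sp{\mathrm{Sp}}
\def\SO{\mathrm{SO}}

\begin{document}

\title[Invariable generation by two random elements]{On the probability that two random elements invariably generate a finite simple group}
\author{Claude}
\date{Autonomous unpublished manuscript}

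\begin{abstract}
We determine, up to absolute constants, the probability that two random elements of a nonabelian finite simple group generate it invariably. The probability has order $r^{-\delta}(1+\log r)^{-3/2}$, where $r$ is the Lie rank or the degree, and $\delta=0.086\ldots$ is the constant of the Erd\H{o}s multiplication table problem. The estimate is uniform in the size of the field. This answers a question of Garzoni and McKemmie, who gave a lower bound of order $1/r$ over very large fields. We also show that almost all invariably generating pairs are drawn from a normal subset of density $r^{-\delta/2+o(1)}$. The proof rests on an identity which trades two random elements of a Weyl group for one random element of a Weyl group of twice the rank.
\end{abstract}

\maketitle

\section{Introduction}
\label{s_intro}

Let $G$ be a finite group. Following Dixon \cite{Dix92}, elements $x,y\in G$ are said to \emph{invariably generate} $G$ if $\gen{x^g,y^h}=G$ for all $g,h\in G$. In this case we write $\gen{x,y}_I=G$. For $x,y$ independent and uniform in $G$, set
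\[
\P_2(G)=\P(\gen{x,y}_I=G).
\]

Two random elements of a finite simple group generate it with probability tending to $1$ as the order grows \cite{Dix69,KaLu,LS}. Every finite simple group is also invariably generated by two elements \cite{GM,KLS}, so that $\P_2(G)>0$. The purpose of this paper is to find the size of $\P_2(G)$.

For a nonabelian finite simple group $G$, let $r=r(G)$ be the untwisted rank if $G$ is of Lie type, the degree if $G$ is alternating, and $1$ if $G$ is sporadic. If $G$ has several such descriptions, any of them may be used. Put
\[
\delta=1-\frac{1+\log\log 2}{\log 2}=0.08607\ldots,\qquad h(r)=\frac{1}{r^{\delta}(1+\log r)^{3/2}}.
\]

\begin{theorem}
\label{t_main}
There are absolute constants $c_1,c_2>0$ such that every nonabelian finite simple group $G$ satisfies
\[
c_1h(r)\leq \P_2(G)\leq c_2h(r).
\]
\end{theorem}

No hypothesis is made on the field, and there are no exceptional families. The same estimate holds for $S_n$ when $n$ is large (Theorem \ref{t_alternating}).

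The function $h$ is familiar from Ford's solution \cite{Ford} of the multiplication table problem, and from its analogue for permutations \cite{EFG1}. The reason for its appearance here is the following exact formula.

\begin{theorem}
\label{t_identity}
Let $x,y\in S_n$ and $\pi\in S_{2n}$ be uniformly random, with $x$ and $y$ independent. The probability that $\gen{x^g,y^h}$ is transitive for all $g,h\in S_n$ is equal to
\[
2\,\P(\pi\text{ fixes exactly two sets of size }n).
\]
\end{theorem}

Our next result locates the invariably generating pairs. Almost all of them consist of two atypical elements.

\begin{theorem}
\label{t_core}
For every $\eps>0$ there is $c=c(\eps)>0$ with the following property. Every nonabelian finite simple group $G$ has a normal subset $S$ with
\[
|S|/|G|=O_\eps(r^{-\delta/2+\eps})
\]
such that the proportion of the invariably generating pairs of $G$ which lie outside $S\times S$ is $O_\eps(r^{-c})$.
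\end{theorem}

By Theorem \ref{t_main}, the exponent $\delta/2$ cannot be increased. For $G=A_n$, the set $S$ consists of the elements with at most about $0.72\log n$ cycles, whereas a typical element has about $\log n$ cycles.

For $x\in G$, let $\P_{\mathrm{inv}}(G,x)$ be the proportion of $y\in G$ with $\gen{x,y}_I=G$. Its average over $x$ is $\P_2(G)$.

\begin{corollary}
\label{c_main}
Let $G$ be a nonabelian finite simple group.
\begin{itemize}
\item[(i)] There is an absolute constant $c>0$ such that $\P_{\mathrm{inv}}(G,x)\leq r^{-\delta-c}$ for all but a proportion $O(r^{-c})$ of the elements $x\in G$.
\item[(ii)] Fix $\eps>0$, draw $t$ independent random elements of $G$, and let $r\to\infty$. The probability that some two of them invariably generate $G$ tends to $0$ if $t\leq r^{\delta/2}$, and tends to $1$ if $t\geq r^{\delta/2+\eps}$.
\end{itemize}
\end{corollary}

We write $X\ll Y$ or $X=O(Y)$ if $|X|\leq CY$ for a constant $C$, and $X\asymp Y$ if $X\ll Y\ll X$. Constants are absolute unless a dependence is indicated.

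\subsection{Context: Theorem \ref{t_main}}

Our starting point is the work of Garzoni and McKemmie \cite[Theorem 1.4]{GMc}. They proved that, for $G$ simple of Lie type of untwisted rank $r$ over $\F_q$,
\begin{equation}
\label{e_gmc}
\P_2(G)\geq c/r+O(r^r/q)
\end{equation}
with $c>0$ absolute. This has content when $q$ is at least of the order of $r^{r+1}$, and they proposed the problem of finding sharp bounds. Theorem \ref{t_main} replaces $1/r$ by the true order of magnitude and removes the error term. We use \eqref{e_gmc} for groups of bounded rank.

In large rank, attention has gone mostly to the number of random elements that are needed. After work of {\L}uczak and Pyber \cite{LP}, it was shown that four random permutations invariably generate $S_n$ with probability bounded away from zero \cite{PPR}, and that three do not \cite{EFG2}. McKemmie \cite{McK} proved analogous statements for classical groups over large fields. In particular $\P_2(G)\to 0$ for alternating groups, and for classical groups when both the rank and the field grow. We are not aware of a published determination of the rate of decay, even for $S_n$.

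We do not obtain an asymptotic formula, and we have not computed $c_1$ and $c_2$. Green and Sawhney \cite{GS} recently found an asymptotic formula for the proportion of permutations fixing a $k$-set. In view of Theorem \ref{t_identity}, their methods may be relevant to $\P_2(G)$.

\subsection{Context: Theorem \ref{t_core}}

Consider the graph on $G$ in which two elements are adjacent when they invariably generate $G$ (see \cite{Gar}). Theorem \ref{t_main} gives its edge density. In bounded rank, apart from the groups $G_2(3^a)$, almost every vertex is adjacent to a positive proportion of the others \cite[Theorem 1.2]{GMc}. Theorem \ref{t_core} shows that the picture in large rank is quite different: almost all edges lie in a small part of the graph.

The number $0.72\ldots=1/(2\log 2)$ has appeared before. It is the critical parameter for the invariable generation of $S_n$ by two permutations drawn from the Ewens distribution; see Brito, Fowler, Junge and Levy \cite{BFJL} and Burnette \cite{Bur}.

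\subsection{Methods}

The main obstruction to invariable generation is a common invariant subset or subspace. We study it in three steps.

First, two permutations of degree $n$ can be regarded as one permutation of degree $2n$ with a marked fixed set of size $n$. The two permutations have no common fixed-set size precisely when the marked set and its complement are the only fixed sets of size $n$. This gives Theorem \ref{t_identity}, and it reduces the upper bound for Weyl groups to the theorem of Eberhard, Ford and Green \cite{EFG1}.

Second, we construct many pairs of partitions with no common partial sum. Here we adapt the argument of Ford \cite{Ford} for isolated divisors, in which a random walk is kept on one side of a barrier.

Third, we pass from the Weyl group to the classical group. The usual approximation by regular semisimple elements costs $O(1/q)$, which may be far larger than $h(r)$. We use instead an exact description of the semisimple part of a random element. It shows that repeated eigenvalues occupy a subspace whose dimension has a rapidly decaying tail, uniformly in $q$. For the lower bound we also need the estimates of Fulman and Guralnick \cite{FG}, which depend on the classification of finite simple groups.

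\section{Pairs of partitions}
\label{s_partitions}

\begin{notation}
\label{n_types}
\begin{itemize}
\item[(i)] $W_m$ denotes either $S_m$ (the \emph{unsigned} case) or $C_2\wr S_m$ (the \emph{signed} case). Its conjugacy classes correspond to partitions, respectively signed partitions, of $m$. We call these \emph{types} of size $m$. In the unsigned case all signs are taken to be $+$.
\item[(ii)] For a type $\mu$, we write $|\mu|$ for its size, $N(\mu)$ for its number of parts, and $z_\mu$ for the order of the corresponding centralizer. A random element of $W_{|\mu|}$ has type $\mu$ with probability $1/z_\mu$. If the parts have distinct lengths $\ell$, then $z_\mu$ is $\prod\ell$ in the unsigned case and $\prod 2\ell$ in the signed case.
\item[(iii)] The \emph{size} of a collection of parts is the sum of their lengths, and its \emph{sign} is the product of their signs.
\item[(iv)] Two types $\mu,\nu$ are \emph{unmatched} if the following holds: whenever a nonempty collection of parts of $\mu$ and a nonempty collection of parts of $\nu$ have the same size and the same sign, they are all of $\mu$ and all of $\nu$.
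\end{itemize}
We apply these terms to elements of $W_m$ through their types.
\end{notation}

\subsection{Unmatched pairs are rare}

We will use the following result.

\begin{theorem}[{\cite{EFG1}}]
\label{t_efg}
Uniformly for $1\leq k\leq n/2$, the proportion of elements of $S_n$ which fix a set of size $k$ is $\asymp h(k)$.
\end{theorem}

\begin{lemma}
\label{l_glue}
Let $a,b\geq1$ and $K\geq 0$. Let $w_1\in W_a$, $w_2\in W_b$ and $\pi\in S_{a+b}$ be uniformly random, with $w_1$ and $w_2$ independent. Then
\[
\P(w_1,w_2\text{ are unmatched},\ N(w_1)+N(w_2)>K)\leq 4\,\P(\pi\text{ fixes an $a$-set},\ N(\pi)>K).
\]
In particular, $w_1$ and $w_2$ are unmatched with probability $O(h(\min\{a,b\}))$.
\end{lemma}

\begin{proof}
Consider the pairs $(w,T)$, where $w\in W_{a+b}$ and $T$ is a set of size $a$ fixed by the underlying permutation of $w$. Their number is
\[
\binom{a+b}{a}|W_a||W_b|=|W_{a+b}|.
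\]
For each $T$, restriction identifies the possible $w$ with $W_a\times W_b$. Say that $T$ is \emph{isolated} for $w$ if $w|_T$ and $w|_{T^c}$ are unmatched. Then the left-hand side in the statement is equal to
\begin{equation}
\label{e_glue}
\frac{1}{|W_{a+b}|}\sum_{w\,:\,N(w)>K}\#\{T: T\text{ is isolated for }w\}.
\end{equation}

Assume that $T$ is isolated, and that $T'\neq T$ is a fixed set with the same size and sign. Then $T\setminus T'$ and $T'\setminus T$ are nonempty fixed sets with equal sizes and equal signs, contained in $T$ and $T^c$ respectively. Hence $T'=T^c$. So $w$ has at most two isolated sets of each sign, and it has none unless it fixes an $a$-set. Since the underlying permutation of a random $w$ is uniform, the inequality follows. For the last assertion, take $K=0$ and apply Theorem \ref{t_efg}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t_identity}]
All the groups $\gen{x^g,y^h}$ are transitive if and only if $x$ and $y$ are unmatched. Use \eqref{e_glue} in the unsigned case, with $a=b=n$ and $K=0$. We saw that if $T$ is isolated, then $T$ and $T^c$ are the only fixed $n$-sets. If $T$ is not isolated, there are nonempty proper fixed subsets $T_1\subset T$ and $T_2\subset T^c$ of equal size, and $(T\setminus T_1)\cup T_2$ is a third fixed $n$-set. Therefore $w$ has two isolated sets if it fixes exactly two $n$-sets, and none otherwise.
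\end{proof}

\subsection{A random walk}

Let $\Po(s)$ denote a Poisson variable of mean $s$, and let $b_1,b_2,\dots$ be independent copies of $\Po(1)$. The ballot theorem (see \cite[Chapter 1]{Tak}) states that, for integers $1\leq k\leq s$,
\begin{equation}
\label{e_ballot}
\P\Big(\sum_{j\leq i}b_j<i\text{ for }1\leq i\leq s,\ \sum_{j\leq s}b_j=s-k\Big)=\frac ks\,\P(\Po(s)=s-k).
\end{equation}
Reversing the order of the $b_j$, we see that this is also the probability that a walk with steps $b_j-1$, started at $k$, first reaches $0$ at time $s$. By Stirling's formula, every value of $\Po(s)$ has probability $O(s^{-1/2})$, and the values $s-1$ and (for $s$ a square) $s-\sqrt s$ have probability $\gg s^{-1/2}$.

\begin{lemma}
\label{l_walk}
Put $D_j=j-(b_1+\dots+b_j)$. There is an absolute constant $C\geq 1$ such that, for every $J\geq1$, the following hold simultaneously with probability $\gg J^{-3/2}$:
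\begin{equation}
\label{e_walk}
D_1,\dots,D_{J}\geq0,\qquad D_J=0,\qquad \sum_{j=1}^J2^{-D_j}\leq C,\qquad \sum_{j=1}^J2^{j-J}b_j\leq C.
\end{equation}
\end{lemma}

\begin{proof}
Let $\ca B$ be the event defined by the first two conditions. For $j,k\geq 0$, let $p_j(k)$ be the probability that $D_1,\dots,D_j\geq0$ and $D_j=k$. The event in \eqref{e_ballot} forces $b_1=0$. Removing this first step, we get
\[
p_j(k)=e\,\frac{k+1}{j+1}\,\P(\Po(j+1)=j-k)\ll\frac{k+1}{(j+1)^{3/2}},\qquad \P(\ca B)=p_J(0)\gg J^{-3/2}.
\]

Let $p'_i(k)$ be the probability that a walk with steps $b_j-1$, started at $1$, stays positive for $i$ steps and is then at $k+1$. Continue such a path so that it first reaches $0$ after $s=(k+1)^2$ further steps. By \eqref{e_ballot}, the continuation has probability $\gg(k+1)^{-2}$, while the probability of first reaching $0$ at time $i+s$ is $O((i+s)^{-3/2})$. Hence
\[
p'_i(k)\ll (k+1)^2(i+1)^{-3/2}.
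\]
Reading the last $J-j$ steps backwards, we have $\P(\ca B,\ D_j=k)=p_j(k)p'_{J-j}(k)$. Therefore
\[
\E\Big[1_{\ca B}\sum_{j=1}^J2^{-D_j}\Big]\ll\sum_{k\geq0}\frac{(k+1)^3}{2^k}\sum_{j=1}^J\frac1{(j+1)^{3/2}(J-j+1)^{3/2}}\ll J^{-3/2}.
\]

Next, fix $j$ and put $i=J-j+1$. If $\ca B$ holds and $D_{J-i}=k$, then $b_j\leq b_j+\dots+b_J=i+k$. Since $k+1\leq i+k$ and $i(J-i+1)\geq J$, we obtain
\[
\E[1_{\ca B}b_j]\leq\sum_{k\geq0}p_{J-i}(k)(i+k)\P(\Po(i)=i+k)\ll\frac{\E[\Po(i)^2]}{(J-i+1)^{3/2}}\ll i^4J^{-3/2}.
\]
So both sums in \eqref{e_walk} have bounded expectation conditionally on $\ca B$. The lemma follows from Markov's inequality.
\end{proof}

\subsection{Many unmatched pairs}

The integers $21,\dots,24$ below are spare parts. They will be used later to adjust parities and signs, and to rule out extension field subgroups.

\begin{proposition}
\label{p_family}
For $m$ sufficiently large, there is a set $\ca A$ of pairs $(A,B)$ of finite sets of integers greater than $24$ with the following properties.
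\begin{itemize}
\item[(i)] The sets $A\cup\{21,22,23\}$ and $B\cup\{24\}$ have no positive subset sum in common.
\item[(ii)] Each of these two sets has sum at most $m/4$.
\item[(iii)] $\displaystyle\sum_{(A,B)\in\ca A}\ \prod_{a\in A}\frac1a\prod_{b\in B}\frac1b\gg m^2h(m)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\ca A$ be the set of all pairs satisfying (i) and (ii). With $C$ as in Lemma \ref{l_walk}, fix an integer $M$ with $2^M\geq 64C+12$, and put $J=\lfloor\log_2m\rfloor-2M$. For $1\leq j\leq J$, let $I_j$ be the set of integers in $[2^{M+j},2^{M+j+1})$, and let $H_j=\sum_{a\in I_j}1/a\geq\log2$.

Fix nonnegative integers $b_1,\dots,b_J$ satisfying \eqref{e_walk}. Their sum is $J$, and $b_j\leq j$. Draw $J$ independent integers, of which $b_j$ are taken from $I_j$, the value $a$ having probability $1/(aH_j)\leq2^{1-M-j}$. Before drawing, assign each of the $J$ draws to $A$ or to $B$, in any one of the $2^J$ possible ways.

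The sum of the integers drawn is at most $\sum_jb_j2^{M+j+1}\leq 2^{1-M}Cm\leq m/8$, so (ii) holds for large $m$. The probability that two of them coincide is at most
\[
\sum_j\binom{b_j}{2}2^{1-M-j}\leq 6\cdot2^{-M}.
\]

Now consider a violation of (i). It involves at least one of the draws, because $24$ is not a subset sum of $\{21,22,23\}$. Let $I_j$ be the highest interval involved. There are at most $16\cdot2^{b_1+\dots+b_j}$ choices for the draws and spare parts that take part. For each choice, the equation determines one draw from $I_j$ in terms of the others. Hence (i) fails with probability at most
\[
\sum_j16\cdot2^{b_1+\dots+b_j}\cdot2^{1-M-j}=32\cdot2^{-M}\sum_j2^{-D_j}\leq32C\cdot2^{-M}.
\]
By the choice of $M$, with probability at least $1/2$ the draws are distinct and give a member of $\ca A$.

A pair $(A,B)$ obtained in this way determines the $b_j$, and it arises from exactly $\prod_jb_j!$ combinations of an assignment and a sequence of draws. So the sum in (iii) is at least
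\[
\sum_{(b_j)}\frac{2^J\prod_jH_j^{b_j}}{2\prod_jb_j!}\geq\frac{(2e\log2)^J}{2}\sum_{(b_j)}\prod_j\frac{e^{-1}}{b_j!}\gg(2e\log2)^JJ^{-3/2},
\]
where the sums run over the solutions of \eqref{e_walk}, and we used Lemma \ref{l_walk}. Finally, $(2e\log2)^{\log_2m}=m^{2-\delta}$.
\end{proof}

To each $(A,B)\in\ca A$ we attach two partitions of $m$.
\begin{itemize}
\item The parts of $\alpha$ are the elements of $A$, the integers $21$ and $22$, optionally $23$, and one further part which brings the size to $m$.
\item The parts of $\beta$ are the elements of $B$, optionally $24$, and one further part which brings the size to $m$.
\end{itemize}
The options may be chosen separately for each pair $(A,B)$. We call the further part the \emph{long part}; its length is at least $3m/4$.

\begin{lemma}
\label{l_alphabeta}
Each of $\alpha,\beta$ has distinct parts, all of length at least $21$. No integer strictly between $0$ and $m$ is a sum of parts of $\alpha$ and also a sum of parts of $\beta$. Distinct members of $\ca A$ give distinct pairs $(\alpha,\beta)$, and
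\[
\sum_{(A,B)\in\ca A}\frac1{z_\alpha z_\beta}\gg h(m).
\]
\end{lemma}

\begin{proof}
Take collections of parts of $\alpha$ and of $\beta$ with the same size. By (ii) in Proposition \ref{p_family}, either both contain the long part or neither does. After taking complements we may assume that neither does, and then both are empty by (i). The estimate follows from (iii), as $z_\alpha\ll m\prod_{a\in A}a$ and $z_\beta\ll m\prod_{b\in B}b$. The other claims are clear.
\end{proof}

\section{Alternating groups}
\label{s_alternating}

\begin{theorem}
\label{t_alternating}
If $n$ is sufficiently large and $G$ is $A_n$ or $S_n$, then $\P_2(G)\asymp h(n)$.
\end{theorem}

\begin{proof}
The group $G$ is transitive on $k$-sets for every $k$, so an invariably generating pair is unmatched. Since $|S_n:G|\leq 2$, Lemma \ref{l_glue} gives $\P_2(G)\ll h(n)$.

For the lower bound, use Lemma \ref{l_alphabeta} with $m=n$. Including or omitting an optional part changes the parity of the corresponding permutations. We choose the options so that $\beta$ is even, and so that $\alpha$ is even if $G=A_n$ and odd if $G=S_n$. With probability $\gg h(n)$, a random pair $(x,y)\in G^2$ has one of the resulting pairs of cycle types.

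Suppose that such a pair does not invariably generate $G$. Then some conjugates of $x$ and $y$ generate a proper subgroup of $G$. This subgroup is transitive, and by our choice of parities it does not contain $A_n$. By \cite[Theorem 1.1]{EFK}, the proportion of elements of $S_n$ which lie in a transitive subgroup not containing $A_n$ is $O(n^{-0.08})$. The probability that both $x$ and $y$ have this property is $O(n^{-0.16})=o(h(n))$.
\end{proof}

\section{Classical groups: preliminaries}
\label{s_prelim}

The centre of a quasisimple group lies in every maximal subgroup, so $\P_2$ is unchanged on passing to the simple quotient. In Sections \ref{s_prelim} and \ref{s_large} we work with the groups $G$ below, and we assume that $n$ is large.
\[
\begin{array}{lllll}
\text{Case}&G&G^+&m&W_m\\ \hline
\mathbf L&\SL_n(q)&\GL_n(q)&n&S_m\\
\mathbf U&\SU_n(q)&\GU_n(q)&n&S_m\\
\mathbf S&\Sp_n(q)&\Sp_n(q)&n/2&C_2\wr S_m\\
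\mathbf O,\ q\text{ odd}&\Omega^\varepsilon_n(q)&\SO^\varepsilon_n(q)&\lfloor n/2\rfloor&C_2\wr S_m\\
\mathbf O,\ q\text{ and }n\text{ even}&\Omega^\pm_n(q)&\Omega^\pm_n(q)&n/2&C_2\wr S_m
\end{array}
\]
In each case $G^+$ is the group of fixed points of a Frobenius endomorphism of a connected reductive group. The index $d=|G^+:G|$ is prime to $q$ and is at most $q+1$. Moreover $m\asymp r$.

Let $V$ be the natural module, and let $F$ be its field of definition, which is $\F_{q^2}$ in case $\mathbf U$ and $\F_q$ otherwise. Eigenvalues are taken in an algebraic closure $\overline F$. Define $\varphi:\overline F^\times\to\overline F^\times$ by $\varphi(\tau)=\tau^{-q}$ in case $\mathbf U$, and $\varphi(\tau)=\tau^q$ otherwise.

\subsection{Maximal tori and semisimple parts}

The following identity is known; it is a consequence of Deligne--Lusztig theory \cite{DL} (see also \cite{Leh}). We include a short proof.

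\begin{lemma}
\label{l_steinberg}
Let $X$ be a connected reductive group with Frobenius endomorphism $\sigma$ and Weyl group $W$. Choose $w\in W$ uniformly, and then choose $t$ uniformly in the corresponding maximal torus $(T_w)_\sigma$. Then the $X_\sigma$-class of $t$ has the same distribution as the class of the semisimple part of a uniformly random element of $X_\sigma$.
\end{lemma}

\begin{proof}
Let $s\in X_\sigma$ be semisimple, and let $Y$ be the identity component of its centralizer in $X$. The unipotent elements commuting with $s$ all lie in $Y$, and the maximal tori of $X$ containing $s$ are the maximal tori of $Y$. By two theorems of Steinberg \cite[Theorems 3.4.1 and 6.6.1]{Car}, the number of unipotent elements of $Y_\sigma$ equals the number of $\sigma$-stable maximal tori of $Y$. Thus the number of elements of $X_\sigma$ with semisimple part $s$ is the number of $\sigma$-stable maximal tori containing $s$.

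The torus $T_w$ has $|X_\sigma|/(|(T_w)_\sigma||C_W(\sigma w)|)$ conjugates under $X_\sigma$ \cite[Section 25]{MT}. So, for a normal set $\ca K$ of semisimple elements, the proportion of elements of $X_\sigma$ with semisimple part in $\ca K$ is
\[
\sum_w\frac1{|C_W(\sigma w)|}\cdot\frac{|\ca K\cap(T_w)_\sigma|}{|(T_w)_\sigma|},
\]
where $\sigma w$ runs over representatives of the $W$-classes in $\sigma W$. This is the claim.
\end{proof}

We recall the maximal tori of $G^+$ (see \cite[Subsection 5.3]{GMc} or \cite[Section 4]{McK}). They are described by types $\omega$ of size $m$. If $G=\Omega^\varepsilon_{2m}(q)$, only the types of sign $\varepsilon$ occur, and a random element of the Weyl group gives such a type with probability $2/z_\omega$. In the other cases every type occurs, with probability $1/z_\omega$. We call the types that occur \emph{admissible}.

A torus of type $\omega$ is a product $T_\omega=\prod_cC_c$ over the parts $c$ of $\omega$. If $c$ has length $\ell$ and sign $\pm$, then
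\[
C_c=\{\tau\in\overline F^\times:\varphi^\ell(\tau)=\tau^{\pm1}\}
\]
is cyclic of order at least $q^\ell-1\geq q^\ell/2$. For $t=(t_c)\in T_\omega$, the part $c$ contributes the eigenvalues $\varphi^i(t_c)$ for $0\leq i<\ell$. In cases $\mathbf S$ and $\mathbf O$ it also contributes their inverses. In case $\mathbf O$ with $n$ odd there is one further eigenvalue, equal to $1$. In cases $\mathbf L$ and $\mathbf U$, the determinant maps each factor $C_c$ onto $G^+/G$.

\begin{lemma}
\label{l_model}
There is a random pair $(\boldsymbol\omega,t)$, with $\boldsymbol\omega$ a type of size $m$ and $t\in T_{\boldsymbol\omega}$, such that the multiset of eigenvalues of $t$ is distributed as that of a uniformly random element of $G$, and the following hold.
\begin{itemize}
\item[(i)] For every type $\omega$ and every $E\subseteq T_\omega$,
\[
\P(\boldsymbol\omega=\omega,\ t\in E)\leq\frac4{z_\omega}\min\Big\{1,(q+1)\frac{|E|}{|T_\omega|}\Big\}.
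\]
\item[(ii)] If $\omega$ is admissible and has at least two parts, then for all subsets $E_c\subseteq C_c$,
\[
\P(\boldsymbol\omega=\omega,\ t_c\notin E_c\text{ for all }c)\geq\frac1{z_\omega}\Big(1-2\sum_c\frac{|E_c|}{|C_c|}\Big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
An element of $G^+$ lies in $G$ if and only if its semisimple part does. Apply Lemma \ref{l_steinberg} to $G^+$, and condition on the event $t\in G$, which has probability $1/d$. For admissible $\omega$ we get
\[
\P(\boldsymbol\omega=\omega,\ t\in E)=\frac{\kappa d}{z_\omega}\cdot\frac{|E\cap G|}{|T_\omega|},
\]
where $\kappa=2$ for orthogonal groups of even dimension, and $\kappa=1$ otherwise.

In cases $\mathbf L$ and $\mathbf U$ the subgroup $T_\omega\cap G$ has index $d$ in $T_\omega$. If $\omega$ has at least two parts, this subgroup projects onto each $C_c$. Both claims follow. In the other cases they follow from $d\leq2$ and $|T_\omega\cap G|\geq|T_\omega|/d$.
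\end{proof}

We say that $t_c\in C_c$ is \emph{regular} if the eigenvalues contributed by $c$ are distinct.

\begin{lemma}
\label{l_regular}
If $c$ has length $\ell$, the proportion of nonregular elements of $C_c$ is at most $12q^{-\ell/2}$.
\end{lemma}

\begin{proof}
If $\tau$ is not regular, then either $\tau=\pm1$, or $\varphi^j(\tau)=\tau^{\pm1}$ for some proper divisor $j$ of $\ell$. The number of such $\tau$ is at most $2+\sum_{1\leq j\leq\ell/2}2q^j\leq6q^{\ell/2}$.
\end{proof}

\subsection{The type of an element}
\label{ss_blocks}

Let $g\in G$. In cases $\mathbf L$ and $\mathbf U$, a \emph{block} of $g$ is an orbit of $\varphi$ consisting of simple eigenvalues of $g$. Its \emph{length} is its cardinality. In cases $\mathbf S$ and $\mathbf O$, a block is an orbit of the group generated by $\varphi$ and inversion, consisting of simple eigenvalues different from $\pm1$. Its length is half its cardinality, and its sign is $+$ or $-$ according as $\varphi$ has two orbits or one orbit on it.

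The blocks of $g$ form a type $\lambda(g)$ of size at most $m$. A block $c$ of length $\ell$ determines a $g$-invariant subspace $V_c$ of $V$. We recall the standard properties of these spaces (see again \cite[Subsection 5.3]{GMc}).
\begin{itemize}
\item[(a)] In case $\mathbf L$, the space $V_c$ is irreducible of dimension $\ell$. In the other cases the spaces $V_c$ are nondegenerate and pairwise orthogonal.
\item[(b)] In case $\mathbf U$, we have $\dim V_c=\ell$. The space is irreducible if $\ell$ is odd. Otherwise it is the sum of two totally isotropic irreducible subspaces of dimension $\ell/2$.
\item[(c)] In cases $\mathbf S$ and $\mathbf O$, we have $\dim V_c=2\ell$. The space is irreducible if $c$ has sign $-$. Otherwise it is the sum of two totally isotropic irreducible subspaces of dimension $\ell$.
\item[(d)] In cases $\mathbf S$ and $\mathbf O$, suppose that $g$ preserves a quadratic form whose polarization is the given bilinear form. Then a sum of spaces $V_c$ is of plus or minus type according to the product of the signs of its blocks.
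\end{itemize}

\begin{lemma}
\label{l_unmatched}
If $\gen{x,y}_I=G$, then $\lambda(x)$ and $\lambda(y)$ are unmatched.
\end{lemma}

\begin{proof}
Otherwise there are nonempty collections of blocks of $x$ and of $y$ with the same sign and the same size $k<m$. They give proper nonzero subspaces of equal dimension, invariant under $x$ and $y$ respectively. Outside case $\mathbf L$ these subspaces are nondegenerate and isometric.

They lie in one orbit of $\GL(V)$ or, by Witt's lemma, of the full isometry group. The stabilizer of such a subspace supplements $G$ in this group. Indeed, in cases $\mathbf L$ and $\mathbf U$ it contains elements of every possible determinant. In case $\mathbf O$ the subspace has dimension at least $2$, so the stabilizer contains reflections of every possible spinor norm. Hence the two subspaces lie in one $G$-orbit, and some conjugates of $x$ and $y$ generate a reducible subgroup.
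\end{proof}

The next proposition compares $\lambda(g)$ with the type of a random element of a slightly smaller Weyl group. It is what makes our estimates uniform in $q$.

\begin{proposition}
\label{p_compare}
Let $g\in G$ be uniformly random, and let $\mu$ be a type of size $m-b$, where $0\leq b\leq m$. Then
\[
\P(\lambda(g)=\mu)\ll\frac1{(b+1)^3z_\mu}.
\]
\end{proposition}

\begin{proof}
We use the pair $(\boldsymbol\omega,t)$ of Lemma \ref{l_model}. Call a part $c$ of $\boldsymbol\omega$ \emph{bad} if $t_c$ is not regular, or if $c$ contributes an eigenvalue in common with another part. In the second case the other part is bad as well. The blocks of $t$ correspond exactly to the parts that are not bad.

So, if $\lambda(t)=\mu$, then $\boldsymbol\omega$ splits as $\mu\cup\nu$ with $|\nu|=b$, and each part of $\nu$ is either nonregular or shares an eigenvalue with another part of $\nu$. For given $\nu$ and $\omega=\mu\cup\nu$, the number of ways of selecting parts of $\omega$ which form a copy of $\mu$ is $z_\omega/(z_\mu z_\nu)$.

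Assume that $b\geq 4$. Fix such a selection, and let $c$ be a longest part of $\nu$, of length $\ell(\nu)$. The other parts of $\nu$ contribute at most $2b$ eigenvalues. By Lemma \ref{l_regular}, the proportion of elements of $T_\omega$ for which $t_c$ is nonregular or equals one of these eigenvalues is at most $16bq^{-\ell(\nu)/2}$. Lemma \ref{l_model}(i) now gives
\begin{equation}
\label{e_compare}
\P(\lambda(g)=\mu)\leq\frac4{z_\mu}\sum_{|\nu|=b}\frac1{z_\nu}\min\big\{1,\ 16b(q+1)q^{-\ell(\nu)/2}\big\}.
\end{equation}
For $b<4$, the same argument gives the bound $4/z_\mu$, which suffices.

The terms of the sum in \eqref{e_compare} with $\ell(\nu)>\sqrt b$ contribute $O(b\,2^{-\sqrt b/2})$. The others contribute at most the probability that a random element of $S_b$ has no cycle longer than $k=\lfloor\sqrt b\rfloor$. Expose the cycles one at a time. If the first $i<k$ cycles have length at most $k$, then at least $(k-i)k$ points remain. The length of the next cycle is uniformly distributed, so it is at most $k$ with probability at most $1/(k-i)$. The probability in question is therefore at most $1/k!$. Both contributions are $O(b^{-3})$.
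\end{proof}

\section{Classical groups of large rank}
\label{s_large}

\subsection{The upper bound}

It is convenient to include alternating groups in the next statement. For $G=A_n$, put $m=n$ and $W_m=S_m$, and let $\lambda(g)$ be the cycle type of $g$. Then Lemma \ref{l_unmatched} and Proposition \ref{p_compare} hold trivially.

\begin{proposition}
\label{p_upper}
Let $G$ be alternating or classical, let $x,y\in G$ be independent and uniform, and let $\ca E$ be any set of pairs of types. Then
\[
\P\big(\gen{x,y}_I=G,\ (\lambda(x),\lambda(y))\in\ca E\big)\ll m^{-2}+\max_{m/2\leq a,b\leq m}\ \sum_{(\mu,\nu)}\frac1{z_\mu z_\nu},
\]
where the sum is over the unmatched pairs $(\mu,\nu)\in\ca E$ with $|\mu|=a$ and $|\nu|=b$. In particular, $\P_2(G)\ll h(m)$.
\end{proposition}

\begin{proof}
By Proposition \ref{p_compare}, the probability that $|\lambda(x)|<m/2$ or $|\lambda(y)|<m/2$ is $O(m^{-2})$. By the same proposition and Lemma \ref{l_unmatched}, the remaining pairs contribute
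\[
\ll\sum_{m/2\leq a,b\leq m}\frac1{(m-a+1)^3(m-b+1)^3}\sum_{(\mu,\nu)}\frac1{z_\mu z_\nu}.
\]
This proves the first assertion. The second follows from Lemma \ref{l_glue}, on taking for $\ca E$ the set of all pairs.
\end{proof}

\subsection{The lower bound}

We refer to \cite{KL} for Aschbacher's classes. We need only the following facts. Members of $\ca C_1$ are reducible. Members of $\ca C_2$ permute the summands of a decomposition of $V$ into at least two subspaces of equal dimension. Members of $\ca C_3$ normalize a field $K\subseteq\mathrm{End}_F(V)$ of prime degree over $F$.

Let $\ca M$ be the set of maximal subgroups of $G$ in $\ca C_1\cup\ca C_2\cup\ca C_3$. When $G=\Sp_n(q)$ with $q$ even, we also include the subgroups $\mathrm O^\pm_n(q)$ in $\ca M$.

\begin{theorem}[{\cite[Theorem 7.7]{FG}; see also \cite[Theorem 8.1]{GMc}}]
\label{t_fg}
For $r$ sufficiently large, the proportion of elements of $G$ lying in a maximal subgroup which does not belong to $\ca M$ is $O(q^{-r/3})$.
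\end{theorem}

We now turn the partitions of Lemma \ref{l_alphabeta} into types suited to $G$. We always include the part $24$ in $\beta$. We include the part $23$ in $\alpha$, except in case $\mathbf U$, where we include or omit it so that the long part of $\alpha$ is odd.

In cases $\mathbf S$ and $\mathbf O$ we must also assign signs. Put $(\varepsilon_1,\varepsilon_2)=(\varepsilon,\varepsilon)$ if $G=\Omega^\varepsilon_{2m}(q)$, and $(\varepsilon_1,\varepsilon_2)=(+,-)$ otherwise. We allow every assignment such that
\begin{itemize}
\item in $\alpha$, the long part has sign $-$ and the parts $21$ and $22$ have sign $+$;
\item the product of the signs is $\varepsilon_1$ for $\alpha$, and $\varepsilon_2$ for $\beta$.
\end{itemize}
A proportion $2^{-5}$ of all assignments is allowed.

Let $\ca F$ be the resulting set of pairs of admissible types. In all cases, Lemma \ref{l_alphabeta} gives
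\begin{equation}
\label{e_weight}
\sum_{(\alpha,\beta)\in\ca F}\frac1{z_\alpha z_\beta}\gg h(m).
\end{equation}

Let $\omega$ be one of the types occurring in $\ca F$. Say that $g\in G$ is \emph{generic of type $\omega$} if the following hold:
\begin{itemize}
\item the eigenvalues of $g$ are distinct, and $\lambda(g)=\omega$;
\item if $\tau$ is an eigenvalue in the longest block, then $F(\tau^j)=F(\tau)$ for $1\leq j\leq n$.
\end{itemize}

\begin{lemma}
\label{l_generic}
For $m$ sufficiently large, the proportion of elements of $G$ which are generic of type $\omega$ is at least $1/(2z_\omega)$.
\end{lemma}

\begin{proof}
Let $t\in T_\omega$. Suppose that every $t_c$ is regular, and that for the long part $c$ the powers $t_c^j$, $1\leq j\leq n$, are regular too. The parts of $\omega$ have distinct lengths, so the eigenvalues of $t$ are distinct and $\lambda(t)=\omega$. All regular elements of $C_c$ have the same degree over $F$, so the second condition holds as well.

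On a cyclic group, the $j$-th power map has fibres of size at most $j$. By Lemma \ref{l_regular}, the sets $E_c$ of excluded values satisfy
\[
\sum_c\frac{|E_c|}{|C_c|}\leq\sum_{\ell\geq21}12\cdot2^{-\ell/2}+12n^2\,2^{-3m/8}<\frac14.
\]
Now apply Lemma \ref{l_model}(ii).
\end{proof}

\begin{lemma}
\label{l_overgroups}
Let $(\alpha,\beta)\in\ca F$, and let $x,y\in G$ be generic of types $\alpha,\beta$ respectively. Then no member of $\ca M$ contains both $x$ and $y$.
\end{lemma}

\begin{proof}
The eigenvalues of $x$ are distinct, so every $x$-invariant subspace is a sum of irreducible constituents of $x$. The same holds for $y$. Let $\tau$ be an eigenvalue in the longest block of $x$. By our choices and by (a)--(c) in Subsection \ref{ss_blocks}, this block gives an irreducible constituent, of dimension $e=[F(\tau):F]>n/2$.

\textbf{Class $\ca C_2$.} Suppose that $x$ permutes the summands of $V=V_1\oplus\dots\oplus V_k$, where $k\geq 2$ and the summands have equal dimension. Then $\tau$ is an eigenvalue of $x$ on the sum of the spaces in some orbit, say of length $j\leq n$. The element $x^j$ stabilizes each space in this orbit, and has $\tau^j$ as an eigenvalue on one of them. That space has dimension at least $[F(\tau^j):F]=e>n/2$, a contradiction.

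\textbf{Class $\ca C_3$.} Suppose that $x$ normalizes a field $K\subseteq\mathrm{End}_F(V)$ of prime degree $b$ over $F$. Then $b\leq n$, and $x^b$ centralizes $K$. The minimal polynomial $f$ of $\tau^b$ has degree $e>n/2$, so it divides the characteristic polynomial of $x^b$ exactly once. Hence $U=\ker f(x^b)$ is irreducible for $x^b$, and the centralizer of $x^b$ acts on $U$ through a field. In particular the actions of $x$ and $K$ on $U$ commute. Since $K$ acts faithfully on $U$, it follows that $x$ centralizes $K$.

Every irreducible constituent of $x$ is the kernel of a polynomial in $x$. It is therefore a $K$-subspace, and its dimension is divisible by $b$. But $x$ has constituents of dimensions $21$ and $11$ in case $\mathbf U$, and of dimensions $21$ and $22$ in the other cases. This is a contradiction.

\textbf{Class $\ca C_1$.} Suppose that $x$ and $y$ stabilize a proper nonzero subspace $U$. In case $\mathbf L$, the integer $\dim U$ is a sum of parts of both $\alpha$ and $\beta$, contrary to Lemma \ref{l_alphabeta}. In the other cases, replacing $U$ by $U\cap U^\perp$ if the latter is nonzero, we may assume that $U$ is totally isotropic or nondegenerate.

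Assume that $U$ is totally isotropic. For each of $x$ and $y$, it is then a sum of totally isotropic constituents, at most one from each block. So $2\dim U$ (in case $\mathbf U$) or $\dim U$ (in cases $\mathbf S$ and $\mathbf O$) is a positive sum of parts of both $\alpha$ and $\beta$. The long part of $\alpha$ is not involved, so this sum is less than $m$. Again we contradict Lemma \ref{l_alphabeta}.

Assume that $U$ is nondegenerate. For each of $x$ and $y$, it is a sum of spaces $V_c$ and possibly, in case $\mathbf O$ with $n$ odd, the fixed line. So $\dim U$ (in case $\mathbf U$) or $\lfloor\dim U/2\rfloor$ (in cases $\mathbf S$ and $\mathbf O$) is a sum of parts of both $\alpha$ and $\beta$, and must be $0$ or $m$. The only possibility is that $G=\Omega_{2m+1}(q)$ and that one of $U,U^\perp$ is a hyperplane, equal to the sum of all the $V_c$ for both $x$ and $y$. By (d), this hyperplane has type $\varepsilon_1=+$ and also type $\varepsilon_2=-$, which is absurd.

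\textbf{Orthogonal subgroups.} Suppose that $G=\Sp_n(q)$ with $q$ even, and that $x$ and $y$ preserve the same quadratic form polarizing to the symplectic form. By (d), this form has type $\varepsilon_1=+$ and also type $\varepsilon_2=-$. This contradiction completes the proof.
\end{proof}

\begin{theorem}
\label{t_classical}
If $G$ is a classical group of sufficiently large rank $r$, over any finite field, then $\P_2(G)\asymp h(r)$.
\end{theorem}

\begin{proof}
The upper bound is in Proposition \ref{p_upper}. By \eqref{e_weight} and Lemma \ref{l_generic}, with probability $\gg h(m)$ a random pair $(x,y)$ is generic of types $(\alpha,\beta)$ for some $(\alpha,\beta)\in\ca F$. By Theorem \ref{t_fg}, the probability that $x$ lies in a maximal subgroup outside $\ca M$ is $O(2^{-r/3})=o(h(m))$, so we may discard these pairs. Genericity is invariant under conjugation, and so Lemma \ref{l_overgroups} shows that all the remaining pairs invariably generate $G$.
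\end{proof}

\section{Proof of Theorems \ref{t_main} and \ref{t_core}}
\label{s_proofs}

\begin{proof}[Proof of Theorem \ref{t_main}]
By Theorems \ref{t_alternating} and \ref{t_classical}, there is an absolute constant $r_0$ such that the statement holds when $r>r_0$. For $r\leq r_0$ the upper bound is trivial, and we need $\P_2(G)\gg1$. For groups of Lie type with $q$ large in terms of $r_0$, this is \eqref{e_gmc}. Only finitely many groups remain, and each of them has $\P_2(G)>0$ by \cite{GM,KLS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t_core}]
We may assume that $\eps\leq1/4$. If $r$ is bounded we can take $S=G$. So assume that $G$ is alternating or classical, with $m$ large. In the classical case $G$ is the simple quotient, and $\lambda(g)$ is defined using any lift of $g$. This is harmless: we construct the set $S$ in the quasisimple group and take its image, which multiplies the density by at most the number of distinct types among the lifts. We deal with this point at the end of the proof, and work in the quasisimple group until then.

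Put $L=\log m$, $\theta=1/(2\log2)$ and $I(z)=z\log z-z+1$. A direct computation gives
\[
2I(\theta)=I(2\theta)=\delta.
\]
For $w\in W_a$ uniform, with $m/2\leq a\leq 2m$, and for $1/2\leq z\leq2$, we have
\begin{equation}
\label{e_mgf}
\E[z^{N(w)}]=\frac{z(z+1)\cdots(z+a-1)}{a!}\ll m^{z-1}.
\end{equation}

Let $S$ be the set of $g\in G$ with $|\lambda(g)|\geq m/2$ and $N(\lambda(g))\leq(\theta+\eps)L$. By Proposition \ref{p_compare}, and by \eqref{e_mgf} with $z=\theta+\eps<1$,
\[
|S|/|G|\ll m^{z-1}z^{-zL}=m^{-I(\theta+\eps)}\leq m^{-\delta/2+\eps}.
\]
The last step holds because $I$ is convex and $I'(\theta)=\log\theta>-1$.

We now bound the probability of an invariably generating pair outside $S\times S$. By Proposition \ref{p_upper} and symmetry, it suffices to bound the probability that random $w_1\in W_a$ and $w_2\in W_b$, with $m/2\leq a,b\leq m$, are unmatched and satisfy $N(w_1)>(\theta+\eps)L$. Write $N_i=N(w_i)$, and let $\eta>0$ be small in terms of $\eps$.

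Consider first the pairs with $N_1+N_2>(2\theta+\eta)L$. By Lemma \ref{l_glue}, and by \eqref{e_mgf} with $z=2\theta+\eta>1$, they contribute $O(m^{-I(2\theta+\eta)})$. Here $I(2\theta+\eta)>\delta$.

For the remaining pairs, put $y=1+\eps/\theta$. Since $\theta<1<y$, these pairs satisfy
\[
1\leq\theta^{N_1+N_2-(2\theta+\eta)L}\,y^{N_1-(\theta+\eps)L}.
\]
Taking expectations and using \eqref{e_mgf}, we find that they contribute $O(m^{-\gamma})$, where
\[
\gamma=2I(\theta)+\theta I(y)-\eta\log(1/\theta).
\]
As $I(y)>0$, we have $\gamma>\delta$ for small $\eta$.

In total we get $O(m^{-\delta-2c})$ for some $c=c(\eps)>0$. Dividing by $\P_2(G)\gg h(m)$ gives the required bound on the proportion of invariably generating pairs outside $S\times S$.

Finally we descend to the simple quotient. Multiplication by a central element $\zeta$ of the quasisimple group commutes with $\varphi$, since $\varphi(\zeta)=\zeta$, and it commutes with inversion in cases $\mathbf S$ and $\mathbf O$, where $\zeta=\pm1$. It therefore permutes the blocks and preserves their lengths and signs. So all lifts of an element have the same type, the set $S$ is a union of cosets of the centre, and its image has the same density and the same property.
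\end{proof}

\begin{proof}[Proof of Corollary \ref{c_main}]
(i) Apply Theorem \ref{t_core} with $\eps=\delta/4$, obtaining a set $S$ and a constant $c'$. By Theorem \ref{t_main},
\[
\frac1{|G|}\sum_{x\notin S}\P_{\mathrm{inv}}(G,x)\ll r^{-\delta-c'}.
\]
The claim follows from Markov's inequality, with $c=\min\{c'/2,\delta/4\}$.

(ii) If $t\leq r^{\delta/2}$, the expected number of invariably generating pairs in the sample is $O(t^2h(r))=o(1)$.

Now let $t\geq r^{\delta/2+\eps}$. Take the set $S$ given by Theorem \ref{t_core} for $\eps/2$, and put $s=|S|/|G|$. Let $p$ be the probability that a random pair lies in $S\times S$ and invariably generates $G$. Then $p\gg h(r)$ for large $r$. Let $Z$ be the number of such pairs in the sample. We have $\E[Z]=\binom t2p$. Disjoint pairs are independent, and two overlapping pairs are both counted with probability at most $ps$. Hence $\mathrm{Var}(Z)\ll t^2p+t^3ps$. By Chebyshev's inequality,
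\[
\P(Z=0)\ll\frac1{t^2p}+\frac s{tp}\ll_\eps r^{-\eps/2}(1+\log r)^{3/2},
\]
which tends to zero.
\end{proof}

\end{document}
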